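\documentclass[a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

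\title{Primes in almost all intervals of length $x^{\varepsilon}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A weighted sieve finds almost primes from type I information, and to find primes one also needs type II information. We prove a type II estimate in almost all intervals of length $x^\varepsilon$, in which one factor is a prime of size up to $x^{1/3-\varepsilon}$. It follows, unconditionally, that the prime number theorem holds in almost all intervals of length $x^\varepsilon$, for every $\varepsilon>0$. Guth and Maynard had proved this for $\varepsilon>2/15$.

As applications, we solve $|\lambda_0+\lambda_1p_1+\lambda_2p_2|<p_1^{\varepsilon}$ in two primes whenever $\lambda_1/\lambda_2<0$. We also find, for all large $x$, a sum of two primes in $[x,x+x^\varepsilon]$ and a product of exactly two primes in $[x,x+x^{1/2+\varepsilon}]$.
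\end{abstract}

\maketitle

\section{Introduction}

Sieve methods turn information about a sequence in arithmetic progressions into the existence of terms with few prime factors. We write $p$, with or without subscripts, for a prime, and $P_k$ for an integer with at most $k$ prime factors.

A classical test case is the inequality
\begin{equation}\label{eq:dio}
|\lambda_0+\lambda_1p+\lambda_2n|<p^{\theta},
\end{equation}
where $\lambda_1/\lambda_2$ is negative and irrational. Vaughan~\cite{Vau} and Harman~\cite{Har84} solved it with $n$ an almost prime and $\theta<0$. By a careful choice of weights in a sieve with switching, Matom\"aki and Zuniga-Alterman~\cite{MZ} obtained infinitely many solutions with $n=P_3$ and $\theta=-0.09$.

Ultimately one would like $n$ to be a prime, and here the parity barrier intervenes. For $\theta\le 0$ this is a problem of the same kind as the twin prime conjecture. The case $\theta>0$, which goes back to Ramachandra~\cite{Ram}, leads to the question of whether almost all intervals $[y,y+y^\theta]$ contain primes.

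Selberg~\cite{Sel} showed in 1943 that, on the Riemann hypothesis, the prime number theorem holds in almost all of these intervals for every $\theta>0$. Unconditionally he needed $\theta>19/77$. Zero density estimates reduced this to $\theta>1/6$ (Huxley~\cite{Hux}) and then to $\theta>2/15$ (Guth and Maynard~\cite{GM}). If one asks only for a lower bound, sieve methods do better: Harman~\cite{Har82} reached $1/10$, Jia~\cite{Jia} reached $1/20$, and Li~\cite{Li1} reached $1/21.5$ and has since announced $1/22$. Much shorter intervals are accessible for integers with a small prime factor, by the method of Matom\"aki and Radziwi\l\l~\cite{MR16}; see~\cite{Ter,MT}.

The purpose of this paper is to reach every positive exponent for the primes themselves.

\begin{thm}\label{th:PNT}
Let $\eps\in(0,1/10)$, $A\ge1$ and $x^\eps\le h\le x^{1/2}$. Then
\[
\Big|\pi(y+h)-\pi(y)-\frac{h}{\log y}\Big|\le\frac{\eps h}{\log y}
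\]
for all but $O_{A,\eps}(x/(\log x)^{A})$ integers $y\in[x,2x]$.
\end{thm}

Longer intervals are covered by the results quoted above. Theorem~\ref{th:PNT} has the following consequences, the first of which solves~\eqref{eq:dio} in two primes for every $\theta>0$.

\begin{thm}\label{th:apps}
Let $\eps>0$.
\begin{enumerate}[(i)]
\item If $\lambda_0,\lambda_1,\lambda_2\in\mathbb R$ and $\lambda_1\lambda_2<0$, then the inequality
\[
|\lambda_0+\lambda_1p_1+\lambda_2p_2|<p_1^{\eps}
\]
has infinitely many solutions.
\item For all large $x$, the interval $[x,x+x^\eps]$ contains a sum of two primes.
\item For all large $x$, the interval $[x,x+x^{1/2+\eps}]$ contains a product of exactly two primes.
\end{enumerate}
\end{thm}

Part (ii) may be compared with the exponent $26/1075$ in~\cite{Li2}; for conditional results see~\cite{Pin}. Our method does not reach $\theta\le0$ in~\eqref{eq:dio}, and it does not prove the density hypothesis.

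The new ingredient is an inverse theorem for sums $\sum\alpha_p\beta_ng(n/p)$, which we state once the notation is in place (see Theorem~\ref{th:inverse}). Its proof first upgrades a weak correlation to an almost exact linear relation, and then exploits that relation by switching the roles of several prime variables.

The upgrade rests on the fact that growth in a finite graph cannot go on for long. Arguments of this kind underlie the entropy criterion of Kaimanovich and Vershik~\cite{KV} and the work of Arora, Barak and Steurer~\cite{ABS} on graphs with many large eigenvalues. A related phenomenon for Hilbert spaces appears in Chevalier and Hrushovski~\cite{CH}. We use no result from these three papers. We also use the device of a short factor in a Dirichlet polynomial, as in~\cite{MR16}. The final sieve is in essence that of Duke, Friedlander and Iwaniec~\cite{DFI}.

The plan is as follows. Section~\ref{se:notation} collects notation and auxiliary results. In Section~\ref{se:setup} we state the inverse theorem and the two propositions on which it depends. The first is proved in Sections~\ref{se:sampling} and~\ref{se:construct}, and the second in Section~\ref{se:switch}. In Section~\ref{se:inverse} we combine them, and in Section~\ref{se:primes} we deduce Theorems~\ref{th:PNT} and~\ref{th:apps}.

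\section{Notation and auxiliary results}\label{se:notation}

Our objects depend on a parameter $x$ which tends to infinity along a sequence. Implied constants may depend on all quantities declared to be fixed. We write $X\lesssim X'$ for $X\le x^{o(1)}X'$. A non-negative quantity is \emph{large} if it is $\gg(\log x)^{-A}$ for some fixed $A$, and \emph{negligible} if it is $\ll_A(\log x)^{-A}$ for every $A$. Thus a quantity that is not negligible is large along a subsequence.

The letter $\gamma$ denotes a small fixed positive number, and $c$ denotes a positive constant that may change between occurrences. Both $c$ and the implied constants in exponents $O(\gamma)$ are independent of $\gamma$. Hence a factor $x^{O(\gamma)}$ can be absorbed into $x^{-c}$.

We write $\E$ for an average and $e(\theta)=e^{2\pi i\theta}$. We fix a smooth even function $\phi\ge0$, supported on $[-1,1]$ and of integral $1$, and put $\widetilde\phi(t)=\int\phi(u)e^{-itu}du$.

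Hilbert spaces are finite-dimensional, with inner products linear in the first variable. A power $\cK^r$ carries the averaged inner product $\E_{j\le r}\langle\zeta_j,\zeta'_j\rangle$. We write $\zeta\otimes\zeta'$ for the operator $\langle\cdot,\zeta'\rangle\zeta$, and $\Pi_V$ for the orthogonal projection onto $V$. The operator and Hilbert--Schmidt norms are $\|\cdot\|_{\op}$ and $\|\cdot\|_{\HS}$.

\subsection{Dirichlet polynomials}
We freely use the divisor bound, the large sieve, and the continuous and discrete mean value theorems; see~\cite[Chapters 7 and 9]{IK}. We need four more standard facts. Put $T_0=\exp((\log x)^{1/10})$.

\begin{lem}\label{le:standard}
\begin{enumerate}[(i)]
\item If $\sigma>0$ and $C>1$ are fixed, $L\asymp x^\sigma$ and $L^{1/4}\le|t|\le x^2$, then $\sum_{L<a\le CL}a^{it}\ll Lx^{-c}$.
\item If $\exp((\log x)^{7/10})\le M\le M'\le x$ and $|t|\le x$, then
\[
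\sum_{M<p\le M'}p^{-1-it}\ll_A\frac{\log x}{1+|t|}+(\log x)^{-A}.
\]
\item If $\cT\subseteq[-x,x]$ is covered by $R$ unit intervals, then
\[
\int_{\cT}\Big|\sum_{n\le N}a_nn^{-it}\Big|^2dt\ll(N+Rx^{1/2})(\log x)\sum_{n\le N}|a_n|^2.
\]
\item If $a_n\ll1$ is supported on $n\asymp x$, and $2\le h\le H\le x/T_0^3$, then
\begin{multline*}
\frac1x\int_x^{2x}\Big|\frac1h\sum_{y<n\le y+h}a_n-\frac1H\sum_{y<n\le y+H}a_n\Big|^2dy\\
\ll\frac1{T_0}+\sup_{T\ge x/h}\frac{x}{hT}\int_{T_0\le|t|\le T}\Big|\sum_n\frac{a_n}{n^{1+it}}\Big|^2dt.
\end{multline*}
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the estimates of Weyl and van der Corput~\cite[Chapter 8]{IK}. Part (ii) comes from the Vinogradov--Korobov region~\cite[Lemma 2]{MR15}. Part (iii) is the Hal\'asz--Montgomery inequality~\cite[Theorem 9.6]{IK}. For (iv) see~\cite[Lemma 14]{MR16} and~\cite[Lemma 1]{Ter}.
\end{proof}

\subsection{A clustering lemma}
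Suppose that vectors attached to the two sides of a bipartite graph correlate along the edges. The next lemma lets us choose the vectors on one side again, in such a way that each vertex on the other side correlates with only a few distinct ones.

\begin{lem}\label{le:cluster}
Let $v,w$ be random variables on a finite probability space, with $v$ taking at most $x^2$ values. Let $\bp(w)$ and $\xi_0(v)$ take values in a subset $\mathcal B$ of the unit ball of a Hilbert space, and suppose that $\E|\langle\bp(w),\xi_0(v)\rangle|^2$ is large. Then, along a subsequence, there are vectors $\xi(v)\in\mathcal B$ and sets $\mathcal L(w)\subseteq\mathcal B$ of size at most $x^\gamma$ such that
\[
\E|\langle\bp(w),\xi(v)\rangle|^2\text{ is large},\qquad
\E\one_{\xi(v)\notin\mathcal L(w)}|\langle\bp(w),\xi(v)\rangle|^2\text{ is negligible}.
\]
\end{lem}

\begin{proof}
Suppose that $\zeta=\xi(v)$ takes $K$ values and that the first average is large. Let $\mathcal L(w)$ consist of the values whose conditional probability given $w$ is at least $x^{-\gamma}$. If the second average is negligible, we stop. Otherwise we pass to a subsequence on which its value $\delta$ is large.

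Put $\rho_\zeta=\E[\one_{\zeta\notin\mathcal L(w)}\,\bp(w)\otimes\bp(w)\mid\zeta]$. Then $\delta\le\E\|\rho_\zeta\|_{\HS}$, so
\[
\delta^2\le\E\tr\rho_\zeta^2=\E\one_{\zeta\notin\mathcal L(w)}\langle\rho_\zeta\bp(w),\bp(w)\rangle\le\E\big\|\E[\one_{\zeta\notin\mathcal L(w)}\rho_\zeta\mid w]\big\|_{\HS}.
\]
Applying the Cauchy--Schwarz inequality and dropping one indicator by positivity, we get
\[
\E_\zeta\sum_{\zeta'}\pi(\zeta,\zeta')\tr(\rho_\zeta\rho_{\zeta'})\ge\delta^4,\qquad
\pi(\zeta,\zeta')=\sum_w\Pr[w\mid\zeta]\Pr[\zeta'\mid w]\one_{\zeta'\notin\mathcal L(w)}.
\]
Here $\pi(\zeta,\zeta')\le x^{-\gamma}$ and $\sum_{\zeta'}\pi(\zeta,\zeta')\le1$. Each $\rho_{\zeta'}$ is a combination of operators $\bp(w)\otimes\bp(w)$ with non-negative coefficients of sum at most $1$. So we can choose vectors $\bp_{\zeta'}\in\mathcal B$ with
\[
\E_\zeta\sum_{\zeta'}\pi(\zeta,\zeta')\langle\rho_\zeta\bp_{\zeta'},\bp_{\zeta'}\rangle\ge\delta^4 .
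\]

Call $\zeta'$ a partner of $\zeta$ if $\langle\rho_\zeta\bp_{\zeta'},\bp_{\zeta'}\rangle\ge\delta^4/2$. With probability at least $\delta^4/4$, the partners of $\zeta$ have $\pi(\zeta,\cdot)$-mass at least $\delta^4/4$, and then there are at least $\delta^4x^\gamma/4$ of them. A uniform random sample of $\lceil4\delta^{-4}x^{-\gamma}K\rceil$ values contains a partner of such a $\zeta$ with probability at least $1/2$. Hence some sample contains a partner of $\zeta$ for a set of $\zeta$ of probability at least $\delta^4/8$.

Define $\xi'(v)=\bp_{\zeta'}$, where $\zeta'$ is in this sample, depends only on $\zeta$, and is a partner of $\zeta$ whenever possible. Then $\E|\langle\bp(w),\xi'(v)\rangle|^2\ge\delta^8/16$ is large, and $\xi'$ takes at most $\max\{1,Kx^{-\gamma/2}\}$ values. Starting from $\xi_0$, this process stops after $O(1/\gamma)$ steps, since the second average vanishes when $K=1$.
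\end{proof}

\section{Set-up and the inverse theorem}\label{se:setup}

The function $g(y)=y^{it}$ has the property that $g(n/p)$ splits as a function of $n$ times a function of $p$. Our main result says that a function which splits even weakly has substantial mass on a few such frequencies. We write $\widehat g(t)=\int_0^\infty g(y)y^{-it}\,dy/y$.

\begin{thm}\label{th:inverse}
Fix $\eps,\eta,c_0>0$. Let $M,Y$ be integers with $x^\eps\le M\le x^{1/3-\eps}$ and $Y\asymp x/M^2$. Let $g$ be smooth and supported on $[c_0Y,Y/2]$, with $|g|\le1$ and $|g'|\le M^2x^{-\eps}$. Suppose that
\[
\frac1x\Big|\sum_{M<p\le2M}\sum_n\alpha_p\beta_n\,g(n/p)\Big|
\]
is large for some $\alpha_p,\beta_n\ll1$. Then, along a subsequence, there is a set $\cT\subseteq[-x,x]$, covered by at most $x^\eta$ unit intervals, such that $\int_{\cT}|\widehat g(t)|^2dt$ is large.
\end{thm}

We first discuss the proof informally. Suppose that $g(n/m)=\alpha(m)\beta(n)$ held exactly. If $n/(m_1m_2)$ is very close to a fraction $a/q$ with $q\asymp M$, then $n/m_1\approx am_2/q$ and $n/m_2\approx am_1/q$. Switching $m_1$ and $m_2$, we find that $\alpha(m)g(am/q)$ takes the same value at $m_1$ and at $m_2$. For fixed $a/q$ the pairs $(m_1,m_2)$ that occur form an expander, so $\alpha(m)g(am/q)$ is constant. This is a strong restriction on $g$.

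However, such triples $(n,m_1,m_2)$ are rare, and a weak correlation gives no control over the two relations simultaneously. We therefore first construct a function $G$ satisfying a linear relation with negligible error (Proposition~\ref{pr:construct}), and only then switch (Proposition~\ref{pr:switch}). Both steps are carried out for vector-valued functions. Together they show that not many independent functions can split weakly with the same $\alpha$. In Section~\ref{se:inverse} we apply this to the dilates of $g$.

We now make the set-up precise. The following assumption is in force until the end of Section~\ref{se:switch}.

\begin{assump}\label{as:all}
Let $\sigma,c_1>0$ be fixed and let $L=\lfloor x^\sigma\rfloor$. The integers $M,Y$ satisfy
\[
M\ge L^{10},\qquad Y\ge ML^{10},\qquad M^2Y\ll x.
\]
We put $N=2MY$ and $\Delta=1/\lceil M^2/L^2\rceil$.
\end{assump}

\begin{lem}\label{le:good}
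All but $\lesssim L^3$ primes $m\in(M,2M]$ satisfy
\begin{equation}\label{eq:good}
\sum_{u\le L}\chi(u)e(\theta u)\ll Lx^{-c}\qquad\text{for all non-principal $\chi\bmod m$ and all $\theta\in\mathbb R$.}
\end{equation}
\end{lem}

\begin{proof}
It suffices to consider the $L^2$ values $\theta\in L^{-2}\mathbb Z/\mathbb Z$. Fix $k$ with $L^k\ge M^2$. For each $\theta$, the large sieve shows that the $2k$th powers of the absolute values of these sums add up, over $m$ and $\chi$, to $\lesssim L^{2k}$. Now take $c=\sigma/(2k)$.
\end{proof}

Let $\cP$ be the set of primes in $(M,2M]$ satisfying~\eqref{eq:good}. In averages, $n$ runs over $[1,N]$, and $m,m',m_i,q$ run over $\cP$. Let
\[
\cF=\{n/m\in(0,Y)\colon m\in\cP,\ m\nmid n\}.
\]
A \emph{cell} is an interval $[i\Delta,(i+1)\Delta)$ with $i\in\mathbb Z$. The points of $\cF$ are $(2M)^{-2}$-separated, so a cell contains $O(L^2)$ of them.

Functions on $\cF$ are extended by zero to all rationals. Let $\cK$ be a Hilbert space and $F\colon\cF\to\cK$. For $y\in\cF\cap[0,1)$ we define the \emph{column}
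\[
F[y]=(F(y+k))_{0\le k<Y}\in\cK^Y.
\]
With $I$ running over the cells in $[0,1)$, we put
\[
R_I(F)=\frac1{L^2}\sum_{y\in I\cap\cF}F[y]\otimes F[y],\quad
\|F\|_*^4=\E_I\tr R_I(F)^2,\quad
\|F\|_2^2=\E_{n,m}\|F(n/m)\|^2 .
\]
Given subspaces $\cV_I\subseteq\cK^Y$, we define $F^\perp$ by $F^\perp[y]=F[y]-\Pi_{\cV_I}F[y]$ for $y\in I$. The map $F\mapsto F^\perp$ is an orthogonal projection for $\|\cdot\|_2$.

\begin{defn}\label{def:structured}
Let $J\ge1$ be fixed and write $\bm=(m_1,\dots,m_J)$. A function $G(n,\bm)$ with values in $\cK$ is \emph{structured} if the following hold.
\begin{enumerate}[({G}1)]
\item We have $\E_{n,\bm}\|G\|^2\le1$. Moreover $G$ is a sum of $x^{O(\gamma)}$ products $\beta(n)\alpha_1(m_1)\dotsm\alpha_J(m_J)$, where $\beta$ is $\cK$-valued, the $\alpha_i$ are scalar, and all factors are bounded by $x^{O(\gamma)}$.
\item There are subspaces $\cV_I$ of dimension $x^{O(\gamma)}$ such that $\E\|G_i^\perp\|_2^2$ is negligible for each $i\le J$. Here $G_i$ is $G$ viewed as a function of $n/m_i\in\cF$, and the average is over the $m_l$ with $l\ne i$.
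\end{enumerate}
\end{defn}

We call $\bg\colon\mathbb R\to\cK$ \emph{admissible} if it is supported on $[c_1Y,Y/2]$, if $\|\bg\|\le1$, and if $\|\bg(y)-\bg(y')\|\ll1/L$ whenever $|y-y'|\le\Delta$. When we write $\bg(n/m)$ we mean the restriction of $\bg$ to $\cF$, so this is $0$ when $m\mid n$.

\begin{prop}\label{pr:construct}
Let $J\ge1$ be fixed and let $\bg$ be admissible. Suppose that
\begin{equation}\label{eq:hyp}
\E_n\|\E_m\alpha(m)\bg(n/m)\|^2\text{ is large for some $\alpha$ with }\E_m|\alpha(m)|^2\le1 .
\end{equation}
Then, along a subsequence, there is a structured $G$ such that $\E_{n,\bm}|\langle\bg(n/m_1),G(n,\bm)\rangle|$ is large.

If $J=1$, we can also arrange that $|\E_{n,m}\langle\bg(n/m),G(n,m)\rangle|$ is large, and that, for every $A$, the function $G$ is within $(\log x)^{-A}$ in mean square of a sum of $(\log x)^{O_A(1)}$ products $\beta(n)\alpha(m)$ with $\|\beta\|\le1$ and $\E_m|\alpha(m)|^2=1$.
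\end{prop}

\begin{prop}\label{pr:switch}
Let $J\ge3$ be fixed, and suppose that
\begin{equation}\label{eq:Jcond}
M^JL^2\le MN\le M^{2J-2}.
\end{equation}
Let $G$ be structured, and put $\cN=[c_1N/2,N/2]$. Then there is a subspace $V\subseteq\cK$ of dimension $x^{O(\gamma)}$ such that $\E_{n,\bm}\one_{\cN}(n)\dist(G(n,\bm),V)^2$ is negligible.
\end{prop}

Note that $\bg(n/m)=0$ for $n\notin\cN$ when $\bg$ is admissible.

\section{Sampling along progressions}\label{se:sampling}

In this section we build the graph to which Lemma~\ref{le:cluster} will be applied, and prove one estimate for each of its sides.

Put $S=\lfloor N/L\rfloor$ and $\cH=\cK^L$. Let $v=(b,s)$ run over the integer pairs with $-N<b\le N$ and $1\le s\le S$. We think of $v$ as the progression $(b+js)_{1\le j\le L}$. For $F\colon\cF\to\cK$ we write
\[
F_{v,m}=\Big(F\Big(\frac{b+js}m\Big)\Big)_{1\le j\le L}\in\cH,\qquad
\omega(v,m)=\frac mL\,\#\{1\le j_0\le L\colon m\mid b+j_0s\}.
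\]

An \emph{edge} is a triple $(v,m,j_0)$ with $1\le j_0\le L$ and $m\mid b+j_0s$. We give it the mass $m/(2NSL|\cP|)\lesssim N^{-2}$, and write $\E^\omega$ for integration against these masses. Thus $\E^\omega f=\E_{v,m}\omega f$ when $f$ depends only on $(v,m)$, and the total mass is $1+o(1)$. Fixing $j$, $m$ and $n=b+js$ with $m\nmid n$, and averaging $\omega$ over $s$, we see that
\begin{equation}\label{eq:marginal}
\E^\omega\|F_{v,m}\|^2\ll\|F\|_2^2 .
\end{equation}

The \emph{shadow} of an edge is the triple $w=(j_0,k,i)$, where $k=(b+j_0s)/m$ and $i=\lfloor Ls/(m\Delta)\rfloor$. It determines all the fractions
\begin{equation}\label{eq:shadow}
\frac{b+js}m=k+(j-j_0)\frac sm\qquad(1\le j\le L)
\end{equation}
up to an error of at most $\Delta$.

\subsection{Edges with a given progression}
For bilinear expressions, the primes $m$ dividing a term of $v$ are a fair sample of $\cP$. This is the step that confines $M$ to sizes below $x^{1/3}$.

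\begin{lem}\label{le:transfer}
Let $F,F'\colon\cF\to\cK$ be bounded by $1$, and let $\zeta(v),\zeta'(v)$ lie in the unit ball of $\cH$. Then
\[
\E_{v,m}(\omega(v,m)-1)\langle F_{v,m},\zeta(v)\rangle\overline{\langle F'_{v,m},\zeta'(v)\rangle}\ll x^{-c}.
\]
\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality it suffices to bound
\[
\E_v\big\|\E_m(\omega(v,m)-1)F_{v,m}\otimes F'_{v,m}\big\|_{\HS}^2=\E_{m,m'}\E_{j,j'\le L}T(j,j'),
\]
where
\[
T(j,j')=\E_v(\omega(v,m)-1)(\omega(v,m')-1)f(b+js)f'(b+j's),
\]
with $f(n)=\langle F(n/m),F(n/m')\rangle$ and $f'(n)=\langle F'(n/m'),F'(n/m)\rangle$. We have $\E_v\omega(v,m)^2\ll M/L$, so the terms with $m=m'$ contribute $\lesssim1/L$.

Fix $m\ne m'$ and put $Q=mm'$. Averaging over $b$ shows that $T(j,j')\ll1$, so the terms with $j=j'$ contribute $O(1/L)$. Let $d=j'-j\neq0$, and write $n=b+js$ and $n'=b+j's$. Only $n,n'\in[1,N]$ coprime to $Q$ matter. The condition $m\mid b+j_0s$ is equivalent to $(j'-j_0)n\equiv(j-j_0)n'\pmod m$, and so
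\[
\omega(v,m)=\frac m{m-1}\sum_{\chi\bmod m}\rho_\chi(j,j')\chi(n)\overline\chi(n'),\qquad
\rho_\chi(j,j')=\E_{j_0\le L}\chi(j'-j_0)\overline\chi(j-j_0).
\]
For the principal character $\rho_\chi=1-2/L$. For any other character, \eqref{eq:good} shows that the Toeplitz matrix $(\chi(j-j_0))_{j,j_0\le L}$ has operator norm $O(Lx^{-c})$, whence $\E_{j,j'}|\rho_\chi(j,j')|^2\ll x^{-c}$. It follows that
\[
(\omega(v,m)-1)(\omega(v,m')-1)=\sum_{\chi\bmod Q}\epsilon_\chi(j,j')\chi(n)\overline\chi(n'),
\]
where $\epsilon_\chi\ll1$ and $\E_{j\ne j'}|\epsilon_\chi(j,j')|\ll x^{-c}$ for every $\chi\bmod Q$. Writing $\widehat f(\chi,\theta)=\sum_nf(n)\chi(n)e(n\theta)$, we obtain
\begin{equation}\label{eq:Tjj}
T(j,j')=\frac1{2NS}\int_0^1\sum_{\chi\bmod Q}\epsilon_\chi(j,j')\widehat f(\chi,\theta)\widehat{f'}(\overline\chi,-\theta)\sum_{s\le S}e(ds\theta)\,d\theta .
\end{equation}

By orthogonality of characters, the function
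\[
\Phi(\theta)=\sum_{\chi\bmod Q}\big(|\widehat f(\chi,\theta)|^2+|\widehat{f'}(\chi,-\theta)|^2\big)
\]
has period $1/Q$, and its integral over a period is at most $2N$. Let $\mathfrak M$ be the set of $\theta\in\mathbb R/\mathbb Z$ such that $\|d_1\theta\|<1/(2QL)$ for some $1\le d_1\le L$, where $\|\cdot\|$ is the distance to the nearest integer. If $\theta$ and $\theta+r/Q$ both lie in $\mathfrak M$, with witnesses $d_1$ and $d_2$, then $\|d_1d_2r/Q\|<1/Q$, and so $Q\mid r$. Hence $\int_{\mathfrak M}\Phi\le2N$. Bounding the sum over $s$ trivially, we see that $\mathfrak M$ contributes $O(x^{-c})$ to~\eqref{eq:Tjj} on average over $j\ne j'$.

Outside $\mathfrak M$, the sum over $s$ is $\ll\min\{QL,\|d\theta\|^{-1}\}$. Since $(d,Q)=1$, the sum of this bound over the $Q$ points $\theta+r/Q$ is $O(QL)$. So the rest of~\eqref{eq:Tjj} is $O(QL/S)=O(1/L)$.
\end{proof}

\subsection{Edges with a given shadow}

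\begin{lem}\label{le:shadow}
Let $F\colon\cF\to\cK$, and let $\zeta(w)$ lie in the unit ball of $\cH$ for each shadow $w$. Then
\[
\E^\omega|\langle F_{v,m},\zeta(w)\rangle|^2\lesssim\|F\|_*^2+L^{-1/2}\|F\|_\infty^2 .
\]
\end{lem}

\begin{proof}
For each shadow we bound the sum over its edges by $\|\sum F_{v,m}\otimes F_{v,m}\|_{\HS}$. There are $O(N^2/L)$ shadows, so the left-hand side is $\lesssim(\Sigma/(LN^2))^{1/2}$, where $\Sigma$ is the sum of $|\langle F_{v,m},F_{v',m'}\rangle|^2$ over the pairs of edges with a common shadow.

In such a pair, $s/m=a+y$ and $s'/m'=a+y'$ with a common integer $0\le a\le A_0:=\lceil S/M\rceil\asymp Y/L$. The fractions $y,y'$ lie in the same one of the $O(M^2/L)$ intervals of length $\Delta/L$ that partition $[0,1)$. We may assume $y,y'\ne0$, since $F$ vanishes at integers. Then each interval contains $O(L)$ possible $y$.

Fix $j_0$ and the interval. By~\eqref{eq:shadow} the inner product equals
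\[
\E_uf_u(k+ua),\qquad f_u(k)=\langle F(uy+k),F(uy'+k)\rangle,
\]
where $u=j-j_0$ runs over $L$ consecutive integers. We majorize the range of $a$ by $\Theta(a)=\max\{0,2-|a|/A_0\}$. The forms
\[
B_d(f,f')=\sum_{k,a\in\mathbb Z}\Theta(a)f(k)\overline{f'(k+da)}
\]
are positive semidefinite and even in $d$. Therefore
\[
\sum_{k,a}\Theta(a)|\E_uf_u(k+ua)|^2=\E_{u,u'}B_{u'-u}(f_u,f_{u'})\le\E_{u,u'}B_{u'-u}(f_u,f_u).
\]

We now sum over $y,y'$, and observe that
\[
\sum_{y,y'}f_u(k)\overline{f_u(k')}=\Big\|\sum_yF(uy+k)\otimes F(uy+k')\Big\|_{\HS}^2\ge0.
\]
So we may bound the coefficient $\E_{u'}\sum_a\Theta(a)\one_{(u'-u)a=k'-k}$ pointwise. It is $\lesssim1/L$ for $k\ne k'$, and it is $O(Y/L^2)$ for $k=k'$. Estimating the terms with $k=k'$ or $y=y'$ trivially, we find that our $j_0$ and our interval contribute to $\Sigma$ an amount
\[
\lesssim\frac1{L^2}\sum_{0<|u|<L}\ \sum_{y\ne y'}\Big|\sum_kf_u(k)\Big|^2+Y^2\|F\|_\infty^4 .
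\]

The numbers $uy$ and $uy'$ are within $\Delta$ of each other and at least $1/(2M)$ from any integer. So their fractional parts $y_1,y_1'$ satisfy $y_1-y_1'=u(y-y')$, and $\sum_kf_u(k)=Y\langle F[y_1],F[y_1']\rangle$. A given pair $y_1\ne y_1'$ arises from $\lesssim1$ triples $(u,y,y')$, because $u$ divides $mm'(y_1-y_1')$ and then determines $y$ and $y'$. Summing over $j_0$ and over the intervals, we obtain
\[
\Sigma\lesssim\frac{Y^2}L\sum_{|y_1-y_1'|\le\Delta}|\langle F[y_1],F[y_1']\rangle|^2+N^2\|F\|_\infty^4 .
\]
Here $y_1,y_1'$ lie in equal or adjacent cells. Thus the last sum is at most $3L^4\sum_I\tr R_I(F)^2\ll L^2M^2\|F\|_*^4$, and the lemma follows.
\end{proof}

\section{Constructing $G$}\label{se:construct}

In this section we prove Proposition~\ref{pr:construct}.

\subsection{Applying the clustering lemma}
Put $\beta_0(n)=\E_m\alpha(m)\bg(n/m)$ and $\xi_0(v)=(\beta_0(b+js))_{j\le L}$. Then
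\[
\E_{v,m}\alpha(m)\langle\bg_{v,m},\xi_0(v)\rangle=\tfrac12\E_n\|\beta_0(n)\|^2 .
\]
By~\eqref{eq:hyp}, the Cauchy--Schwarz inequality and Lemma~\ref{le:transfer}, $\E^\omega|\langle\bg_{v,m},\xi_0(v)\rangle|^2$ is large. To a shadow $w=(j_0,k,i)$ we attach
\[
\bp(w)=\big(\bg(k+(j-j_0)i\Delta/L)\big)_{j\le L}\in\cH,
\]
where $\bg$ is evaluated as a function on $\mathbb R$. By admissibility, $\|\bg_{v,m}-\bp(w)\|^2\ll1/L$ on every edge with $m\nmid s$. The other edges have total mass $O(1/M)$.

We may therefore apply Lemma~\ref{le:cluster} to the normalized measure on edges, with $\mathcal B$ the set of vectors all of whose coordinates have norm at most $1$. It provides $\xi(v)=(\xi_j(v))_{j\le L}$ and sets $\mathcal L(w)$. Put
\[
\kappa(v,m)=\langle\bg_{v,m},\xi(v)\rangle,\qquad \delta^2=\E^\omega\one_{\xi(v)\notin\mathcal L(w)}|\kappa(v,m)|^2 .
\]
Then $|\kappa|\le1$, the number $\delta$ is negligible, and $\E^\omega|\kappa|^2$ is large. By Lemma~\ref{le:transfer}, $\E_{v,m}|\kappa|^2$ is also large.

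We claim that, for every $F\colon\cF\to\cK$ and every function $\psi$ with $|\psi(v)|\le1$,
\begin{equation}\label{eq:key}
\E_{v,m}\psi(v)\overline{\kappa(v,m)}\langle F_{v,m},\xi(v)\rangle\ll\delta\|F\|_2+x^\gamma\|F\|_*+x^{-c}\|F\|_\infty .
\end{equation}
Indeed, Lemma~\ref{le:transfer} lets us replace $\E_{v,m}$ by $\E^\omega$. By~\eqref{eq:marginal}, the edges with $\xi(v)\notin\mathcal L(w)$ contribute $O(\delta\|F\|_2)$. On the remaining edges, $\xi(v)$ is one of at most $x^\gamma$ vectors determined by $w$. For these we use the Cauchy--Schwarz inequality and apply Lemma~\ref{le:shadow} at most $x^\gamma$ times.

\subsection{Approximating $\kappa$ by a function of low rank}
Take a singular value decomposition $\bg(n/m)=\sum_l\mathbf b_l(n)\alpha_l(m)$. Here the $\alpha_l$ are an orthonormal basis of $L^2(\cP)$, the $\mathbf b_l$ are orthogonal, and the numbers $\mu_l=\E_n\|\mathbf b_l(n)\|^2$ have sum at most $1$. From $\mu_l\alpha_l(m)=\E_n\langle\bg(n/m),\mathbf b_l(n)\rangle$ we get $|\alpha_l|\le\mu_l^{-1/2}$. Write $\kappa(v,m)=\sum_l\kappa_l(v)\alpha_l(m)$, so that $\sum_l|\kappa_l(v)|^2\le1$. We claim that, for all $\tau>0$,
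\begin{equation}\label{eq:tail}
\E_v\sum_{\mu_l\le\tau}|\kappa_l(v)|^2\ll\tau^{1/4}\log x+L^{-1/2}.
\end{equation}

Let $\Xi(n,n')=\|\sum_{\mu_l\le\tau}\mathbf b_l(n)\otimes\mathbf b_l(n')\|_{\HS}^2$. Then $\Xi\le1$, and $\E_{n,n'}\Xi=\sum_{\mu_l\le\tau}\mu_l^2\le\tau$. Since $\kappa_l(v)=\E_j\langle\mathbf b_l(b+js),\xi_j(v)\rangle$, the square of the left-hand side of~\eqref{eq:tail} is at most
\[
\E_v\E_{j,j'}\Xi(b+js,b+j's).
\]
The terms with $j=j'$ contribute at most $1/L$. A pair $n\ne n'$ occurs with probability $O(d(|n-n'|)/N^2)$, where $d(\cdot)$ is the divisor function. So the other terms contribute $O(\tau^{1/2}(\log x)^{3/2})$, by the Cauchy--Schwarz inequality. This proves~\eqref{eq:tail}.

Taking $\tau$ to be a suitable negative power of $\log x$, we find an index $l_0$ such that both $\mu_{l_0}$ and $\E_v|\kappa_{l_0}(v)|^2$ are large.

\subsection{The function $G$}
Let $\kappa^\sharp=\sum_{\mu_l>x^{-\gamma}}\kappa_l\alpha_l$, and choose $\psi_0(v)$ of modulus $1$ with $\psi_0(v)\kappa_{l_0}(v)^{J-1}\ge0$. We define
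\[
G(n,\bm)=\E_{s\le S}\E_{j\le L}\,\psi_0(v)\xi_j(v)\prod_{i=1}^J\kappa^\sharp(v,m_i),\qquad v=(n-js,s).
\]
Property (G1) follows by expanding $\kappa^\sharp$ and using $\E_m|\kappa^\sharp(v,m)|^2\le1$. For any $F\colon\cF\to\cK$ we have
\begin{equation}\label{eq:adjoint}
\E_n\langle F(n/m_i),G(n,\bm)\rangle=2\,\E_v\overline{\psi_0(v)}\langle F_{v,m_i},\xi(v)\rangle\prod_{l=1}^J\overline{\kappa^\sharp(v,m_l)} .
\end{equation}
In particular
\[
\E_{n,\bm}\langle\bg(n/m_1),G\rangle\prod_{i=2}^J\alpha_{l_0}(m_i)=2\,\E_v|\kappa_{l_0}(v)|^{J-1}\sum_{\mu_l>x^{-\gamma}}|\kappa_l(v)|^2\ge2\,\E_v|\kappa_{l_0}(v)|^{J+1},
\]
which is large. As $\alpha_{l_0}$ is bounded by a power of $\log x$, this gives the required correlations. The approximation statement for $J=1$ follows from~\eqref{eq:tail}.

It remains to verify (G2). Regard each of the $x^{O(\gamma)}$ functions $\beta$ in (G1) as the function $n/m\mapsto\beta(n)$ on $\cF$. Let $\cV_I$ be spanned by the eigenvectors of $\sum_\beta R_I(\beta)$ with eigenvalue greater than a number $\tau$, to be chosen. This operator has trace $x^{O(\gamma)}$, so $\dim\cV_I\le x^{O(\gamma)}/\tau$.

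By the Cauchy--Schwarz inequality, $R_I(G_i^\perp)\le x^{O(\gamma)}\sum_\beta R_I(\beta^\perp)$ as operators, and the last sum has operator norm at most $\tau$. Moreover, a unit vector of $\cV_I$ can be written as $L^{-1}\sum_{\beta}\sum_{y\in I\cap\cF}z_{\beta,y}\beta[y]$ with $\sum|z_{\beta,y}|^2\le1/\tau$. Hence
\[
\|G_i^\perp\|_*^4\le x^{O(\gamma)}\tau,\qquad\|G_i^\perp\|_\infty\le x^{O(\gamma)}\tau^{-1/2},
\]
uniformly in the $m_l$ with $l\ne i$. We choose $\tau=x^{-O(\gamma)}$ so that $\|G_i^\perp\|_*\le x^{-2\gamma}$.

Let $G^0$ be defined like $G$, with $\kappa$ in place of $\kappa^\sharp$. By~\eqref{eq:tail}, $G-G^0$ has negligible mean square. So, up to a negligible error,
\[
\E\|G_i^\perp\|_2^2=\E_{n,\bm}\langle G_i^\perp(n/m_i),G(n,\bm)\rangle\quad\text{equals}\quad\E_{n,\bm}\langle G_i^\perp(n/m_i),G^0(n,\bm)\rangle .
\]
We rewrite the last expression by the analogue of~\eqref{eq:adjoint} for $G^0$. For fixed $m_l$ with $l\ne i$, we then apply~\eqref{eq:key} with $F=G_i^\perp$ and $\overline\psi=\psi_0\prod_{l\ne i}\kappa(\cdot,m_l)$. Averaging over these $m_l$ gives $O(\delta+x^{-\gamma}+x^{-c})$, which is negligible. This proves Proposition~\ref{pr:construct}.

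\section{Switching the prime variables}\label{se:switch}

In this section we prove Proposition~\ref{pr:switch}. We write $|\bm|=m_1\dotsm m_J$.

\subsection{A sparse measure}
We restrict attention to those $(n,\bm)$ for which $n/|\bm|$ is very close to a fraction $a/q$. Let $q\in\cP$ and the integers $a_1\in(A_1,2A_1]$ and $a_2\in(L,CL]$ be independent and uniformly distributed, and put $a=a_1a_2$. Here $A_1\asymp NM^{1-J}/L\ge L$ and $C\asymp1$ are chosen so that $qn/(a_1|\bm|)\in[2L,CL/2]$ whenever $n\in\cN$. Define
\[
\int f\,d\nu_\delta=\E_{n,\bm}\one_{\cN}(n)\,\E_{q,a}\frac1\delta\phi\Big(\frac1\delta\log\frac{qn}{a|\bm|}\Big)f(q,a,n,\bm).
\]
We use the two values $\delta_0=L^{-1/2}$ and $\delta_1=L/(2MN)$. Summing over $a_2$, we see that under $\nu_{\delta_0}$ the pair $(n,\bm)$ has density $\asymp\one_{\cN}(n)$.

The measure $\nu_{\delta_1}$ is supported on $|qn-a|\bm||\le L$, and each point $(q,a,n,\bm)$ has mass $\lesssim1/(LMN)$. There are $\lesssim MN$ points with $qn=a|\bm|$, so their total mass is $\lesssim1/L$. Let $\nu$ be $\nu_{\delta_1}$ with these points removed. On the support of $\nu$ we have $q\nmid a|\bm|$.

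\begin{lem}\label{le:fair}
Let $i\le J$. Suppose that $f(n,\bm)$ is a sum of $x^{O(\gamma)}$ products $f_1(n,m_i)f_2((m_l)_{l\ne i})$ with factors bounded by $x^{O(\gamma)}$. Then $\int f\,d\nu=\int f\,d\nu_{\delta_0}+O(x^{-c})$.
\end{lem}

\begin{proof}
It suffices to treat one product with $|f_1|,|f_2|\le1$, and with $\nu_{\delta_1}$ in place of $\nu$. By Fourier inversion, the difference of the two integrals is
\[
\frac1{2\pi}\int\big(\widetilde\phi(\delta_1t)-\widetilde\phi(\delta_0t)\big)\big(\E\,a_2^{-it}\big)F_1(t)F_2(t)\,dt,
\]
where
\[
F_1(t)=\E\,\one_{\cN}(n)f_1\cdot\Big(\frac n{m_i}\Big)^{it},\qquad F_2(t)=\E\,f_2\cdot\Big(\frac{q}{a_1\prod_{l\ne i}m_l}\Big)^{it}.
\]
The product of the first two factors is $O(x^{-c}(1+\delta_1|t|)^{-2})$. For $|t|\le L^{1/4}$ this holds because $\widetilde\phi$ is Lipschitz, for $L^{1/4}\le|t|\le x^2$ by Lemma~\ref{le:standard}(i), and for larger $|t|$ by the decay of $\widetilde\phi$.

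The integral of $|\sum_rz_re^{it\theta_r}|^2$ over an interval of length $1/\delta_1$ is $\ll\delta_1^{-1}\sum_{|\theta_r-\theta_{r'}|\le\delta_1}|z_rz_{r'}|$. The sum $F_1$ has $O(MN)$ terms of size $\lesssim1/(MN)$, and by the divisor bound each frequency is within $\delta_1$ of $\lesssim L$ others. The sum $F_2$ has $O(MN/L)$ terms of size $\lesssim L/(MN)$, and each frequency is within $\delta_1$ of $\lesssim1$ others. So $|F_1|^2$ and $|F_2|^2$ both have integral $\lesssim1$ over every such interval, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

In particular $\int\|G\|^2d\nu\ll1$.

\subsection{Intersecting subspaces}
Let $X$ be a function of $(q,a,n,\bm)$. We say that $X$ \emph{controls} $G$ if there are subspaces $V_X\subseteq\cK$ of dimension $x^{O(\gamma)}$, depending only on the value of $X$, such that $\int\dist(G,V_X)^2d\nu$ is negligible.

For each $i$, the cell containing $n/m_i$ controls $G$. To see this, attach to the cell $I+k$ the space of $k$th coordinates of the vectors in $\cV_I$. By (G2), the squared distance from $G$ to this space has negligible integral against $\nu_{\delta_0}$; the terms with $m_i\mid n$ contribute only $x^{O(\gamma)}/M$. By (G1), Lemma~\ref{le:fair} applies to this squared distance.

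\begin{lem}\label{le:intersect}
Suppose that $X$ and $X'$ both control $G$, and that each of them determines $Z$. For each value of $Z$, let $\E_{X|Z}$ denote an average over values of $X$ lying above it. Suppose that
\begin{equation}\label{eq:mix}
\int\tr(\sA_X\sB_{X'})\,d\nu\lesssim\max_Z\|\E_{X|Z}\sA_X\|_{\op}^{1/2}+x^{-c}
\end{equation}
for all families $\sA_X,\sB_{X'}$ of positive semidefinite operators on $\cK$ of trace at most $1$. Then $Z$ controls $G$.
\end{lem}

\begin{proof}
Let $\Pi_X$ and $\Pi'_{X'}$ be the projections onto the given subspaces, of rank at most $D=x^{O(\gamma)}$. Let $V_Z$ be spanned by the eigenvectors of $\E_{X|Z}\Pi_X$ with eigenvalue greater than $\tau$, so that $\dim V_Z\le D/\tau$. Put $Q_Z=1-\Pi_{V_Z}$. Applying~\eqref{eq:mix} with $\sA_X=Q_Z\Pi_XQ_Z/D$ and $\sB_{X'}=\Pi'_{X'}/D$, we get
\[
\int\|\Pi'_{X'}Q_Z\Pi_X\|_{\HS}^2\,d\nu\lesssim D^2(\tau^{1/2}+x^{-c}).
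\]
On the other hand,
\[
\|Q_ZG\|^2=\langle Q_ZG,G\rangle\le\|\Pi'_{X'}Q_Z\Pi_X\|_{\HS}\|G\|^2+\|G\|\big(\|G-\Pi_XG\|+\|G-\Pi'_{X'}G\|\big).
\]
The second term has negligible integral. So does the first, for a suitable $\tau=x^{-O(\gamma)}$, because $\|G\|\le x^{O(\gamma)}$ pointwise.
\end{proof}

\subsection{Removing the variables $m_i$}
For a non-empty set $\mathcal I\subseteq\{1,\dots,J\}$, put $Z_{\mathcal I}=(q,a,(m_l)_{l\notin\mathcal I})$. We show by induction on $|\mathcal I|$ that $Z_{\mathcal I}$ controls $G$. On the support of $\nu$ we have
\begin{equation}\label{eq:near}
\Big|\frac n{m_i}-\frac aq\prod_{l\ne i}m_l\Big|\le\frac L{M^2}\le\Delta .
\end{equation}
So $Z_{\{i\}}$ leaves at most three possibilities for the cell of $n/m_i$. Adding the three subspaces settles the case $|\mathcal I|=1$.

Now let $i,j\in\mathcal I$ be distinct. We apply Lemma~\ref{le:intersect} with
\[
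Z=Z_{\mathcal I},\qquad X=(Z,m_i)=Z_{\mathcal I\setminus\{i\}},\qquad X'=(Z,m_j)=Z_{\mathcal I\setminus\{j\}},
\]
and with $\E_{X|Z}$ the average over $m_i\in\cP$. To check~\eqref{eq:mix}, fix $q$, $a$ and all $m_l$ with $l\ne i,j$. There are $O(N)$ ways of doing so. Put $r=a\prod_{l\ne i,j}m_l$; we may assume that $q\nmid r$. We must bound
\begin{multline*}
\sum_{0<|h|\le L}\ \sum_{rm_im_j\equiv h\ (q)}\tr(\sA_{Z,m_i}\sB_{Z,m_j})\\
=\frac1{q-1}\sum_{\chi\bmod q}\chi(r)\sum_{0<|h|\le L}\overline\chi(h)\,\tr\Big(\sum_m\chi(m)\sA_{Z,m}\sum_{m'}\chi(m')\sB_{Z,m'}\Big).
\end{multline*}
The principal character contributes $O(LM\|\E_m\sA_{Z,m}\|_{\op})$. The elements of $\cP$ are distinct modulo $q$, so by~\eqref{eq:good} and Parseval's identity the other characters contribute $O(LMx^{-c})$. Multiplying by $O(N)$ and by the point mass $\lesssim1/(LMN)$ gives~\eqref{eq:mix}.

Taking $\mathcal I=\{1,\dots,J\}$, we conclude that $(q,a)$ controls $G$.

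\subsection{Removing the fraction $a/q$}
Finally we apply Lemma~\ref{le:intersect} with $X=(q,a)$, with $X'$ the cell of $n/m_1$, and with $Z$ constant. The average $\E_X$ is uniform over the $O(NM^{2-J})$ possible pairs $(q,a)$.

Write $r=m_2\dotsm m_J$. Each triple $(q,a,r)$ comes from $O(L)$ points in the support of $\nu$, and there are $O(MN/L^2)$ cells in $[0,Y)$. By~\eqref{eq:near} and the Cauchy--Schwarz inequality over the cells,
\[
\Big(\int\tr(\sA_X\sB_{X'})\,d\nu\Big)^2\lesssim\frac1{L^2MN}\sum_{\substack{|ar/q-a'r'/q'|\le3\Delta\\ q\nmid ar,\ q'\nmid a'r'}}\tr(\sA_{q,a}\sA_{q',a'}).
\]

If $(r,r')>1$, then $arq'-a'r'q$ is $O(L^2)$ and is divisible by a prime greater than $M$, so it vanishes. Then $q=q'$ and $ar=a'r'$. There are $\lesssim MN$ such terms, and they contribute $\lesssim L^{-2}$.

If $(r,r')=1$, then for given $q,a,q',a'$ the reduced fraction $r/r'$ lies in an interval of length $O(L^2/(MN))$. By~\eqref{eq:Jcond} there are $O(M^{2J-2}L^2/(MN))$ choices for it. These terms contribute
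\[
\ll\frac{M^{2J-2}}{(MN)^2}\Big\|\sum_{q,a}\sA_{q,a}\Big\|_{\HS}^2\ll\|\E_X\sA_X\|_{\HS}^2\le\|\E_X\sA_X\|_{\op}.
\]

Thus~\eqref{eq:mix} holds, and there is a single subspace $V$ of dimension $x^{O(\gamma)}$ such that $\int\dist(G,V)^2d\nu$ is negligible. By Lemma~\ref{le:fair} the same is true with $\nu_{\delta_0}$ in place of $\nu$. This proves Proposition~\ref{pr:switch}.

\section{Proof of Theorem~\ref{th:inverse}}\label{se:inverse}

Pass to a subsequence on which $\log M/\log x$ has a limit $\vartheta\in[\eps,1/3-\eps]$, and put $J=\lceil1/(2\vartheta)\rceil+1\ge3$. Then $(J-1)\vartheta\ge1/2$. We also have $J\vartheta<1$, since $J=3$ when $\vartheta\ge1/4$, and $J\vartheta<1/2+2\vartheta$ in general. Take
\[
\sigma=\min\{\eps,1-J\vartheta\}/20,\qquad c_1=c_0/4,\qquad Y'=\lceil Y/L\rceil,\qquad N'=2MY'.
\]
Both $(M,Y)$ and $(M,Y')$ satisfy Assumption~\ref{as:all}. Since $MN'\asymp x/L$, the second pair also satisfies~\eqref{eq:Jcond}.

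Let $\cU$ be the set of primes in $(L,2L]$. We put
\[
\bg(y)=(g(uy))_{u\in\cU}\in\cK:=\mathbb C^{|\cU|}.
\]
Then $g$ is admissible for $(M,Y)$ and $\bg$ is admissible for $(M,Y')$.

\subsection{Passing to the dilates}
We first show that $\bg$ satisfies~\eqref{eq:hyp}. This is not immediate, because $\beta_n$ may vanish on all multiples of primes in $\cU$. In this subsection we work with the pair $(M,Y)$.

In the hypothesis of the theorem, the terms with $p\notin\cP$ or $p\mid n$ contribute $O(1/L)$. So $g$ satisfies~\eqref{eq:hyp}, by the Cauchy--Schwarz inequality. Let $G$ be the scalar function given by Proposition~\ref{pr:construct} with $J=1$, viewed as a function on $\cF$. Put
\[
\varpi(n)=\E_{u\in\cU}\,u\one_{u\mid n}\ll\log x .
\]
We claim that
\begin{equation}\label{eq:extend}
|\E_{n,m}(\varpi(n)-1)g(n/m)\overline{G(n/m)}|\text{ is negligible}.
\end{equation}

By (G2) we may replace $G$ by $G-G^\perp$, whose columns lie in the spaces $\cV_I$. At a cost $x^{O(\gamma)}/L$ we may also take $g$ to be constant on cells. Expand the columns in an orthonormal basis of $\cV_I$, and apply the Cauchy--Schwarz inequality in the row index $k$. It then suffices to show that, for every cell $I\subseteq[0,1)$ and all $|z_y|\le1$,
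\begin{equation}\label{eq:cov}
\E_{0\le k<Y}\Big|\frac1{L^2}\sum_{y=r/m\in I\cap\cF}z_y\big(\varpi(r+km)-1\big)\Big|^2\lesssim\frac1L.
\end{equation}
By the Chinese remainder theorem,
\[
\E_k(\varpi(r+km)-1)(\varpi(r'+km')-1)=\frac1{|\cU|^2}\sum_{u\in\cU}\big(u\one_{u\mid rm'-r'm}-1\big)+O\Big(\frac{L^2}Y\Big).
\]
This is $\lesssim1/L$ if $r/m\ne r'/m'$, and it is $\lesssim1$ in any case. So~\eqref{eq:cov} and~\eqref{eq:extend} hold.

It follows that $|\E_{n,m}\varpi(n)g(n/m)\overline{G(n/m)}|$ is large. By the last statement of Proposition~\ref{pr:construct}, it remains large with $G$ replaced by some product $\beta(n)\alpha(m)$, where $|\beta|\le1$ and $\E_m|\alpha(m)|^2=1$. Hence the left-hand side of
\[
\E_{n\le N}\varpi(n)\big|\E_m\overline{\alpha(m)}g(n/m)\big|^2\ll\E_{n\le N'}\big\|\E_m\overline{\alpha(m)}\bg(n/m)\big\|^2
\]
is large. This is~\eqref{eq:hyp} for $\bg$.

\subsection{Locating the frequencies}
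We now apply Propositions~\ref{pr:construct} and~\ref{pr:switch} to $\bg$, with the pair $(M,Y')$. They give a structured $G$ and a subspace $V\subseteq\cK$ of dimension $x^{O(\gamma)}$. Since
\[
|\langle\bg,G\rangle|\le\|\Pi_V\bg\|\,\|G\|+\|\bg\|\dist(G,V),
\]
the average $\E_{n,m}\|\Pi_V\bg(n/m)\|^2$ is large. A cell contains $O(L^2)$ points of $\cF$, and $\bg$ varies by $O(1/L)$ on it. So, by Plancherel's theorem,
\begin{equation}\label{eq:planch}
\int_0^\infty\|\Pi_V\bg(y)\|^2\frac{dy}y=\frac1{2\pi}\int|\widehat g(t)|^2K(t)\,dt\quad\text{is large},
\end{equation}
where $K(t)=\|\Pi_V(u^{it})_{u\in\cU}\|^2\le1$.

The function $K$ is a sum of $\dim V$ terms $|\E_uz_uu^{it}|^2$ with $\E_u|z_u|^2=1$. Fix $k$ with $L^k\ge x$. The discrete mean value theorem, applied to $k$th powers, gives $\sum_tK(t)^k\lesssim(\dim V)^k$ for every $1$-separated set of points $t\in[-x,x]$. Hence
\[
\cT=\{t\in[-x,x]\colon K(t)>x^{-\gamma}\}
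\]
is covered by $x^{O(\gamma)}$ unit intervals. This is at most $x^\eta$ if $\gamma$ is small enough.

Finally, $\int|\widehat g|^2\ll1$, and the bound for $g'$ gives $\int_{|t|>x}|\widehat g|^2\ll x^{-2\eps}$. So the complement of $\cT$ contributes negligibly to~\eqref{eq:planch}. This proves Theorem~\ref{th:inverse}.

\section{Proofs of Theorems~\ref{th:PNT} and~\ref{th:apps}}\label{se:primes}

\subsection{Type II sums}

\begin{prop}\label{pr:typeII}
Let $\eps>0$ and $\exp((\log x)^{7/10})\le M\le x^{1/3-\eps}$, with $M$ an integer. Let $M\le M'\le2M$ and $|\beta_n|\le2$, and put
\[
P(t)=\sum_{M<p\le M'}p^{-1-it},\qquad B(t)=\sum_{x/(2M)\le n\le3x/M}\beta_nn^{-1-it}.
\]
Then, for every $A$,
\[
\int_{T_0\le|t|\le x^{1-\eps}}|P(t)B(t)|^2dt\ll_{A,\eps}(\log x)^{-A}.
\]
\end{prop}

\begin{proof}
If $M\le x^\eps$, this follows from Lemma~\ref{le:standard}(ii) and the mean value theorem for $B$. Suppose then that $M>x^\eps$ and that the integral is large along some sequence.

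Put $T_1=T_0^{1/2}$, $T_2=x^{1-\eps/2}$ and $\Psi(u)=T_2\phi(T_2u)-T_1\phi(T_1u)$. The transform $\widetilde\Psi(t)=\widetilde\phi(t/T_2)-\widetilde\phi(t/T_1)$ is real. It is $1+o(1)$ in the range of integration, and it is $O(\min\{1,|t|/T_1\})$ everywhere. Define
\[
g(y)=\sum_{p\nmid n}\frac{\beta_n}{pn}(\Psi*\Psi)\Big(\log\frac{py}n\Big),\qquad R(t)=\sum_{p\nmid n}\frac{\beta_n}{pn}\Big(\frac np\Big)^{-it},
\]
with $p$ and $n$ in the ranges above. Then $\widehat g=R\widetilde\Psi^2$.

The difference $\overline PB-R$ is a Dirichlet polynomial of length $O(x/M^2)$ with coefficients $O(1/x)\cdot M$. Hence the mean value theorem gives
\begin{equation}\label{eq:R0}
\int|\overline PB-R|^2\widetilde\Psi^2\,dt\ll T_2/x+M^{-2}.
\end{equation}
It follows that
\[
\sum_{p\nmid n}\frac{\overline{\beta_n}}{pn}\,g(n/p)=\frac1{2\pi}\int|R(t)|^2\widetilde\Psi(t)^2dt
\]
is large. The numbers $\log(n/p)$ with $p\nmid n$ are separated by $\gg1/x$, so $g\ll1$ and $yg'(y)\ll T_2$. Also $g$ is supported on $y\asymp x/M^2$, and restoring the terms with $p\mid n$ changes the last sum by $O(1/M)$.

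We may therefore apply Theorem~\ref{th:inverse} to a constant multiple of $g$, with $\eps/2$ in place of $\eps$ and with $\eta=1/10$. In view of~\eqref{eq:R0}, we find that $\int_{\cT}|PB|^2\widetilde\Psi^2$ is large for some $\cT\subseteq[-x,x]$ covered by $x^{1/10}$ unit intervals. But $|P\widetilde\Psi|$ is uniformly negligible on $[-x,x]$ by Lemma~\ref{le:standard}(ii), while $\int_{\cT}|B|^2\ll\log x$ by Lemma~\ref{le:standard}(iii). This is a contradiction.
\end{proof}

\subsection{Type I sums}

\begin{lem}\label{le:typeI}
Let $a_n=\sum_{d\mid n}z_d$, where $|z_d|\le1$ and $z_d$ is supported on $d\le D\le x$. For every integer $h\ge1$,
\[
\frac1x\sum_{x\le y\le2x}\Big|\frac1h\sum_{y<n\le y+h}a_n-\sum_d\frac{z_d}d\Big|^2\ll\Big(1+\frac{D^2}x\Big)\frac{(\log x)^3}h .
\]
\end{lem}

\begin{proof}
The expression inside the absolute value is a trigonometric polynomial in the integer $y$, whose frequencies are fractions with denominator at most $D$. Its mean square over a full period is
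\[
\frac1{h^2}\sum_{d,d'}\frac{z_d\overline{z_{d'}}}{[d,d']}\Big(\#\{j,j'\le h\colon(d,d')\mid j-j'\}-\frac{h^2}{(d,d')}\Big)\ll\frac{(\log x)^3}h .
\]
The claim follows from the large sieve.
\end{proof}

\subsection{The weighted sieve and the proof of Theorem~\ref{th:PNT}}
We may assume that $x$ and $h$ are integers. Put $H=\lfloor x/T_0^3\rfloor$. For a sequence $a=(a_n)$, write
\[
\mathcal D(a)=\frac1x\sum_{x\le y<2x}\Big|\frac1h\sum_{y<n\le y+h}a_n-\frac1H\sum_{y<n\le y+H}a_n\Big|.
\]
Trivially $\mathcal D(a)\ll x^{-1}\sum_{x<n\le3x}|a_n|$.

Let $\eta>0$ be small in terms of $\eps$, and put $z=x^{1/3-\eta}$ and $z_0=\exp((\log x)^{3/4})$. Let $\rho(n,z)$ be the indicator that $n$ has no prime factor below $z$. We use the weights
\[
W(n)=1-\sum_{\substack{p\mid n\\ z\le p\le2x^{1/2}}}1,
\]
which satisfy $|W(n)|\le2$ for $n\le3x$.

We first compare $\rho(n,z)W(n)$ with the indicator function of the primes, for $x<n\le3x$. Put $\mathcal R=[z,2x^{1/3}]\cup[x^{1/2}/2,2x^{1/2}]$. If $\rho(n,z)=1$ and $n$ has no prime factor in $\mathcal R$, then either $n$ is prime and $W(n)=1$, or $n=p_1p_2$ with $p_1<x^{1/2}/2$ and $W(n)=0$. So the difference of the two functions is
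\[
\ll\sum_{\substack{p\mid n\\p\in\mathcal R}}\ \sum_{d\mid n}\lambda_d^+,
\]
where $\lambda_d^+$ is an upper bound sieve of level $x^{\eps/4}$ with $|\lambda_d^+|\le1$ and $\sum\lambda_d^+/d\ll_\eps1/\log x$. By Lemma~\ref{le:typeI} with $D=2x^{1/2+\eps/4}$, the averages of this majorant over $(y,y+h]$ and $(y,y+H]$ are $O_\eps(\eta/\log x)$, apart from $O(x^{1-\eps/4})$ values of $y$.

The prime number theorem holds in $(y,y+H]$. By Markov's inequality and the choice of $\eta$, it therefore suffices to prove that
\begin{equation}\label{eq:goal}
\mathcal D(\rho(\cdot,z)W)\ll(\log x)^{-A-2}.
\end{equation}
Buchstab's identity gives
\[
\rho(n,z)W(n)=\rho(n,z_0)W(n)-\sum_{\substack{n=pk\\ z_0\le p<z}}\rho(k,p)W(k).
\]

In the first term we use the fundamental lemma of the sieve~\cite[Lemma 6.3]{IK}. It allows us to replace $\rho(n,z_0)$ by an upper bound sieve of level $x^{\eps/4}$, with an error of mean absolute value $O(\exp(-\frac\eps4(\log x)^{1/4}))$. The resulting sequence has the form required in Lemma~\ref{le:typeI}, with $D=2x^{1/2+\eps/4}$. So its contribution to~\eqref{eq:goal} is negligible.

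In the second term we split the range of $p$ into $O((\log x)^{A+4})$ intervals $(M,M']$, with $M$ an integer and $M'\le M(1+(\log x)^{-A-3})$. In each of them we replace $\rho(k,p)$ by $\rho(k,M)$. This affects only those $k$ with a prime factor in $[M,M']$, so the error has mean absolute value
\[
\ll(\log x)^{-A-3}\sum_{p<z}\frac1p\ll(\log x)^{-A-2}.
\]
On $(x,3x]$, each remaining piece agrees with a sequence, bounded by $O(\log x)$, whose Dirichlet polynomial is of the form $P(t)B(t)$. We apply Lemma~\ref{le:standard}(iv). For $T\le x^{1-\eps/2}$ we use Proposition~\ref{pr:typeII}, with $\min\{\eta,\eps/2\}$ in place of $\eps$. For larger $T$ the mean value theorem gives $O(x^{-\eps/2}(\log x)^2)$. So each piece contributes negligibly, uniformly in $M$. This proves~\eqref{eq:goal} and Theorem~\ref{th:PNT}.

\subsection{Proof of Theorem~\ref{th:apps}}
We may assume that $\eps$ is small. Fix $C>1$, and call $y\in[X/C,CX]$ good if $[y,y+X^{\eps/2}]$ contains a prime. By Theorem~\ref{th:PNT}, the $y$ that are not good have measure $o(X)$. Take $C$ sufficiently large.

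For (i), there is for every large $X$ some $y\in[X,2X]$ such that $y$ and $-(\lambda_0+\lambda_1y)/\lambda_2$ are both good. For (ii), take $X=x$ and choose $y\in[x/3,2x/3]$ such that $y$ and $x-y$ are both good. For (iii), take $X=x^{1/2}$ and choose $y\in[2X,3X]$ such that $y$ and $x/y$ are both good. In each case the two primes so obtained have the required property.

\end{document}
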